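# The Space Complexity of Euclidean Clustering: Beyond Coresets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to polylogarithmic factors, the number of bits needed to preserve all Euclidean $(k,z)$-clustering costs within a factor $1\pm\varepsilon$. The result covers every fixed $z\ge1$, every $k\ge2$ and every dimension $d\gtrsim\log(k/\varepsilon)$. For $k$-means and $k$-median the answer is $\tilde\Theta(kd/\varepsilon^2)$, which is polynomially less than the space taken by an optimal coreset. The bound is attained on sliding windows and in dynamic streams. We also show that sliding windows force an extra factor $\log W$, where $W$ is the window length. If only near-optimal centers are required, the space for $k$-means and $k$-median is $\tilde\Theta(kd/\varepsilon)$ when $d\ge\varepsilon^{-2}$.

## 1. Introduction

Fix a real $z\ge1$; constants may depend on $z$. The data is a multiset $X\subseteq[\Delta]^d$. For a nonempty set $C\subset\mathbb R^d$ of at most $k$ centers, write
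$$f_C(x)=\operatorname{dist}(x,C)^z,\qquad \operatorname{cost}(C)=\sum_{x\in X}f_C(x),\qquad \mathrm{OPT}=\min_C\operatorname{cost}(C).$$
An **$\varepsilon$-oracle** is a data structure that returns $(1\pm\varepsilon)\operatorname{cost}(C)$ for all $C$ simultaneously. A coreset is one kind of oracle.

A stream is fixed in advance and has at most $n$ updates. We consider two models, each of which includes insertion-only streams.

- In the *sliding-window model*, $X$ consists of the last $W$ points.
- In the *dynamic model*, points are inserted and deleted. They carry distinct $O(\log n)$-bit identifiers. For distinct points, a hash value serves as the identifier.

Space is measured in bits and includes random seeds. Put $\Lambda=\log(nkd\Delta/\varepsilon)$. The notation $\tilde O$ hides powers of $\Lambda$, and "whp" means with failure probability $2^{-c\Lambda}$ for an arbitrarily large constant $c$. Our algorithms succeed with probability $0.9$ at any fixed time. Our lower bounds need only success probability $2/3$.

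### Previous results

**Coresets.** The optimal coreset size is
$$M=\tilde\Theta\big(\min\{k^{(2z+2)/(z+2)}\varepsilon^{-2},\ k\varepsilon^{-z-2}\}\big)$$
points [CLSS, CLSSS, HLW, HHLX]. Together with the dimension-dependent coresets of [CSS], this gives $k$-means oracles of
$$\tilde O\big(kd\,\varepsilon^{-2}\cdot\min\{\sqrt k,\ \varepsilon^{-2},\ d\}\big)\ \text{bits}.\tag{1}$$
Offline, the dimension reduction of [FSS] also yields $\tilde O(k(d+M)/\varepsilon^2)$ bits for $k$-means. This helps only when $d>k/\varepsilon^2$.

**Streams.** Woodruff, Zhong and Zhou [WZZ] maintain a $k$-means coreset on sliding windows in $\tilde O(kd/\varepsilon^4)$ bits. They ask whether windows require a logarithmic overhead. In insertion-only streams, [CWWZ, WWXZ] match the space of offline coresets. In dynamic streams, following [BFLSY, HSYZ], oracles for $z\in\{1,2\}$ are known with $\tilde O(kd\operatorname{poly}(1/\varepsilon))$ bits, even against adaptive adversaries [GJKWXZ].

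**Lower bounds.** Coreset lower bounds do not apply to general data structures. For those, Zhu, Tian, Huang and Huang [ZTHH] proved a bound of $\Omega(kd\min\{\varepsilon^{-2},d/\log d\})$ bits. They concluded that coresets are optimal for constant $k$ and large $d$, and asked whether this remains true for large $k$.

### New results

Define
$$\Gamma=\begin{cases}\varepsilon^{-2},&1\le z\le2,\\ \min\{k^{1-2/z}\varepsilon^{-2},\ \varepsilon^{-z}\},&z>2.\end{cases}$$

**Theorem 1.** In both models, an $\varepsilon$-oracle can be maintained in $\tilde O(kd\,\Gamma)$ bits. Updates and cost queries take time polynomial in $k,d,1/\varepsilon,\Lambda$.

In the lower bounds below, $k\ge2$, $\varepsilon$ is below a small constant, and $n,\Delta$ exceed a fixed polynomial in $kd/\varepsilon$.

**Theorem 2.** Let $d\ge c\log(k/\varepsilon)$ for a large constant $c$.

(a) Every $\varepsilon$-oracle, even one built offline, needs $\Omega(kd\,\Gamma/\log^4(1/\varepsilon))$ bits in the worst case.

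(b) If $k\ge3$ and $(k/\varepsilon)^4\le W\le n/2$, then maintaining one on a sliding window needs $\Omega(kd\,\Gamma\log W/\log^4(1/\varepsilon))$ bits.

**Theorem 3.** Let $1\le z\le2$. In both models, centers of cost at most $(1+\varepsilon)\mathrm{OPT}$ can be computed in $\tilde O(kd/\varepsilon+k/\varepsilon^3)$ bits. For $d\ge1/\varepsilon$, this task needs $\Omega(kd/\varepsilon)$ bits, even in insertion-only streams.

Theorem 1 removes the entire last factor of (1). With Theorem 2(a), it settles the problem of [ZTHH] up to polylogarithmic factors. Theorem 2(b) answers the question of [WZZ] for every algorithm that preserves all costs, as theirs does. By contrast, the offline space depends on $|X|$ only through $\log\log|X|$ [ZTHH].

A bound $\tilde\Omega(kd/\varepsilon)$ for $k$-means under turnstile matrix updates appears in [DDWY]. The algorithm of Theorem 3 extracts its centers by exhaustive search, in exponential time. For $d<\varepsilon^{-2}$, the exact complexity of finding centers alone remains open.

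**The main idea.** Estimating one cost takes about $\varepsilon^{-2}$ sampled points, and sketching a point to accuracy $\varepsilon$ takes about $\varepsilon^{-2}$ numbers. These costs need not multiply. We apply multilevel Monte Carlo [Gi] to the dimension of a random projection: level $j$ stores about $4^{-j}\varepsilon^{-2}$ points in about $4^j$ dimensions. One query then costs $\tilde O(\varepsilon^{-2})$ bits, and $\tilde O(kd)$ repetitions handle all queries. Most of the remaining work is to sample from the stream without storing the sampled points in full.

## 2. Anchors and samples

We use the following form of the Johnson–Lindenstrauss lemma.

**Fact 4** [CW]. For a suitable $b=O(\alpha^{-2}\Lambda)$, let $S$ be a $b\times d$ matrix with $O(\Lambda)$-wise independent uniform entries $\pm b^{-1/2}$. For each fixed $v$, whp $\|Sv\|^2=(1\pm\alpha)\|v\|^2$.

In all our uses, $S$ has a seed of $O(\Lambda^2)$ bits.

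An **anchoring** gives each $x\in X$ an anchor $a(x)\in[\Delta]^d$ and a radius $r_x\ge\|x-a(x)\|$. It uses $\tilde O(k)$ anchors and has a *budget* $G$ such that
$$\sum_{x\in X}r_x^z\le G=\tilde O(\mathrm{OPT}),\tag{A1}$$
$$f_C(a(x))/r_x^z=\tilde O\big(k\operatorname{cost}(C)/G\big)\quad\text{for all $C$ and all $x$ with $r_x>0$}.\tag{A2}$$

**Proposition 5.** The following hold in both models.

(a) With $\tilde O(kd+k/\varepsilon)$ bits and probability $0.98$, one obtains the anchors and budget of an anchoring. One also obtains, for all $C$, an estimate of the *anchor cost* $\sum_xf_C(a(x))$ with error at most $\varepsilon\operatorname{cost}(C)$.

(b) Fix $R\ge k$, $t\ge1$, and $b\times d$ matrices $\pi_1,\dots,\pi_R$ over $\{0,\pm1\}$ whose entries the algorithm can compute. If $G>0$, then $\tilde O(Rtb)$ further bits suffice to recover, whp, $R$ samples of $X$ with these properties:

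- Given the anchoring and the matrices, the samples are independent.
- Each sample includes the points pairwise independently. Point $x$ is included with probability $p_x$, equal to $\min\{1,tr_x^z/G\}$ rounded up to a power of two (or $0$ if $r_x=0$).
- For each $x$ in sample $i$, the algorithm learns $a(x)$, $r_x$, $p_x$ and $\pi_ix$.

The proof is in Section 4. If $G=0$, every point equals its anchor, so (a) is already an oracle. Minimizing it over a fine grid containing $[\Delta]^d$ gives near-optimal centers.

In applications of the proposition we therefore assume $G>0$. Then $\mathrm{OPT}>0$, so two distinct grid points share an optimal center, and $\mathrm{OPT}\ge2^{-z}$. By rescaling $\varepsilon$, it suffices throughout to achieve error $O(\varepsilon)$.

## 3. The multilevel estimator

**Lemma 6.** Fix $x,a,c\in\mathbb R^d$, and let $S$ be as in Fact 4 with $O(4^j\Lambda)$ rows. Whp,
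$$\|a-c\|+\|S(x-c)\|-\|S(a-c)\|=\|x-c\|\pm2^{-j}\|x-a\|.$$

*Proof.* Let $E=\operatorname{span}(x-c,a-c)$. Let $T$ be the symmetric operator on $E$ with $\langle v,Tv\rangle=\|Sv\|^2$. Apply Fact 4 to the vectors of an orthonormal basis of $E$ and to their sum. With suitable constants, this gives $\|T-I\|\le\alpha:=2^{-j}/3$.

The function $\|Sv\|-\|v\|$ on $E$ is positively homogeneous. At a unit vector $v$, its gradient is $Tv/\sqrt{\langle v,Tv\rangle}-v$, which has norm at most $2\alpha/\sqrt{1-\alpha}\le3\alpha$. So the function is $2^{-j}$-Lipschitz. Compare its values at $x-c$ and $a-c$. ∎

**Lemma 7.** Condition on the success of Proposition 5(a), and let $R\ge k$. With $\tilde O(R\Gamma)$ further bits, any fixed $\operatorname{cost}(C)$ can be estimated within a factor $1\pm O(\varepsilon)$ with failure probability $2^{-R}$. This is apart from one whp recovery event that does not depend on $C$.

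*Proof.* Choose $\eta=\varepsilon/\operatorname{poly}(\Lambda)$ small enough, and put $J=\lceil\log_2(1/\eta)\rceil$. Then choose $m=\tilde O(\Gamma)$ large enough, with $m\ge4^J$.

*What is stored.* We use $O(R)$ independent repetitions. For each level $j=1,\dots,J$, a repetition has its own matrix $S_j$ from Lemma 6 and its own sample with $t=m4^{-j}$. It stores $S_jx$ for the sampled points. By Proposition 5(b), level $j$ takes
$$\tilde O(R\cdot m4^{-j}\cdot4^j)=\tilde O(R\Gamma)$$
bits over all repetitions, including seeds.

*The estimate.* Put $F=\operatorname{cost}(C)$, $D_x=\operatorname{dist}(a(x),C)$ and $g(x)=f_C(x)-D_x^z$. We already have an estimate of the anchor cost, so it remains to estimate $\sum_xg(x)$. By (A1) and the triangle inequality,
$$\sum_x(r_x+D_x)^z=O(G+F)=\tilde O(F).\tag2$$
Set $g_0=0$. For $j\ge1$, set
$$g_j(x)=\Big(\min_{c\in C}\big[\|a(x)-c\|+\|S_jx-S_jc\|-\|S_j(a(x)-c)\|\big]\Big)_+^z-D_x^z.$$
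We store $S_{j-1}x$ along with $S_jx$ at each level $j\ge2$, at a constant-factor cost. Then both $g_j(x)$ and $g_{j-1}(x)$ can be computed for points sampled at level $j$.

Whp, Lemma 6 holds in a given repetition for all $x\in X$, $c\in C$ and $j\le J$. Condition on such matrices. Then
$$|g_j(x)-g(x)|=O\big(2^{-j}r_x(r_x+D_x)^{z-1}\big)\qquad(0\le j\le J).\tag3$$
Let $X'=\{x:r_x>\eta D_x\}$, and let $p_{x,j}$ be the sampling probability at level $j$. The repetition returns
$$Z=\sum_{j=1}^J\ \sum_{x\in X'\text{ sampled at level }j}\frac{g_j(x)-g_{j-1}(x)}{p_{x,j}}.$$

*Bias.* The expectation telescopes to $\sum_{x\in X'}g_J(x)$. Apply (3) with $j=J$ on $X'$ and with $j=0$ outside $X'$. The bias is $O(\eta)\sum_x(r_x+D_x)^z$, which is at most $\varepsilon F$ by (2).

*Variance.* Terms with $p_{x,j}=1$ have no variance. For the others, $p_{x,j}\ge m4^{-j}r_x^z/G$. This factor $4^{-j}$ cancels the one obtained by squaring (3). Hence
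$$\operatorname{Var}Z=O(JV/m),\qquad V=G\sum_{x\in X'}(r_x+D_x)^z\,(1+D_x/r_x)^{z-2}.$$
If $z\le2$, then (2) gives $V=\tilde O(F^2)$. If $z>2$, we have two bounds:

- On $X'$ we have $D_x/r_x<1/\eta$, so $V=\tilde O(\varepsilon^{2-z}F^2)$.
- By (A2), $V=\tilde O\big(GF\,(kF/G)^{1-2/z}\big)=\tilde O(k^{1-2/z}F^2)$.

In every case $V=\tilde O(\varepsilon^2\Gamma F^2)$. Our choice of $m$ makes $\operatorname{Var}Z\le\varepsilon^2F^2/10$.

By Chebyshev's inequality, each repetition has error at most $2\varepsilon F$ with probability at least $0.8$. The median of the repetitions fails with probability at most $2^{-R}$. ∎

**Proof of Theorem 1.** Suppose first that all centers of $C$ are farther than $d\Delta/\varepsilon$ from $[\Delta]^d$. Then all grid points have the same cost up to a factor $1+O(\varepsilon)$, and we return the estimated anchor cost.

Otherwise, discard the centers farther than $2d\Delta/\varepsilon$ from $[\Delta]^d$. They serve no grid point. Round the remaining centers to a grid of spacing $2^{-O(\Lambda)}$, fine enough that the cost changes by at most $\varepsilon2^{-z}\le\varepsilon\,\mathrm{OPT}$.

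There are $2^{O(kd\Lambda)}$ rounded queries. Apply Lemma 7 with $R=O(kd\Lambda)$ and take a union bound. All operations here and in Section 4 take polynomial time. ∎

## 4. Proof of Proposition 5

### 4.1 Sliding windows

We run Meyerson's algorithm [Me] with restarts, as in [BELVZ].

**Anchors.** Run one copy for each guess $\gamma=1,2,4,\dots$, up to the first guess exceeding $n(d\Delta)^z$. Put $\varphi=\gamma/k$ and $K=O(k\Lambda^2)$.

A copy works in epochs, each starting with no anchors. An arriving point at distance $\delta$ from the epoch's anchors has *charge* $\min\{1,\delta^z/\varphi\}$. It becomes its own anchor with that probability. Otherwise it is permanently assigned to the nearest anchor.

The epoch ends when its number of anchors or its total charge reaches $K$. Thus $\sum\|x-a(x)\|^z\le(K+1)\varphi$ in each epoch. We retain the current and the previous epoch.

*Claim.* If $\gamma\ge\mathrm{OPT}$, then whp these two epochs cover the window.

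It suffices to show that no epoch both starts and ends within the window. Let $C^*$ be optimal for the window, with centers in its convex hull. Classify the window points by their nearest center and by which of the intervals $[0,\frac12),[\frac12,1),[1,2),\dots$ contains their distance to it. There are $O(k\Lambda)$ classes. Points in a class of the first kind coincide.

Consider an epoch that starts in the window. Once a class contains one of its anchors, each later point $x$ of the class has $\delta\le3\operatorname{dist}(x,C^*)$. Such points have total charge at most $3^z\mathrm{OPT}/\varphi\le3^zk$.

A class accumulates charge $u$ without opening an anchor with probability at most $e^{-u}$. So the total charge is $O(k\Lambda^2)$ whp. The number of anchors is also $O(k\Lambda^2)$ whp, because $\exp(\#\text{anchors}-(e-1)\cdot\text{charge})$ is a supermartingale. A union bound over starting times proves the claim, for a large enough constant in $K$.

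At query time we use the least guess whose two epochs cover the window. If $\gamma=1$, then $\varphi\le1$, every point equals its anchor, and we set $G=0$. Otherwise the claim gives $\gamma<2\,\mathrm{OPT}$.

**Radii.** Let $\operatorname{rank}(x)$ be the number of points assigned to $a(x)$ that arrived no earlier than $x$. Put $r_x=0$ if $x=a(x)$. Otherwise put
$$r_x^z=\|x-a(x)\|^z+\varphi/\operatorname{rank}(x).$$
At all times, the sum of $r_x^z$ over the two epochs is at most $G:=2(K+1)\varphi(2+\ln n)=\tilde O(\gamma)$. This gives (A1).

If $x$ is in the window, so are all points counted by its rank. Hence $\operatorname{rank}(x)f_C(a(x))$ is at most the anchor cost, which is $O(G+\operatorname{cost}(C))$. Dividing by $\varphi$ gives (A2).

For each anchor, keep an exponential histogram [DGIM]. It counts the window points assigned to that anchor within a factor $1\pm\eta$, using $\tilde O(1/\eta)$ bits. Taking $\eta=\varepsilon/\operatorname{poly}(\Lambda)$ proves (a).

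**Samples.** For each sample $i$, an arriving point $x$ draws a uniform number $u\in[0,1)$ of $O(\Lambda)$ bits. We keep a record of $x$ as long as $u<p_x$ and its epoch is retained. This is possible because $r_x$ never increases.

The record contains $\pi_ix$, $u$, the arrival time, $\|x-a(x)\|^2$, a pointer to the anchor, and the anchor's point count at arrival. It takes $\tilde O(b)$ bits. By the Chernoff bound, whp each guess holds $O(Rt+\Lambda)$ records at all times. This proves (b). ∎

### 4.2 Dynamic streams

We use the heavy-cell approach of [BFLSY, HSYZ] after a projection to logarithmic dimension. Hash functions are pairwise independent unless stated otherwise.

A *bucket* stores the number of its items and the sum of their descriptions. It supports deletions, and it reveals its item when the count is one.

**Cells.** Let $\Phi$ be an unnormalized sign matrix from Fact 4 with $q=O(\Lambda)$ rows. Whp, for all $x,y\in X$,
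$$\tfrac12\|x-y\|\le\|\Phi(x-y)\|_\infty\le2\sqrt q\,\|x-y\|.$$
Let $L=\lceil\log_2(d\Delta)\rceil$, and choose $\sigma$ uniformly from $\{0,\dots,2^L-1\}^q$. For $0\le\ell\le L$, the level-$\ell$ cell of $x$ is $\lfloor(\Phi x+\sigma)/2^\ell\rfloor$. Add a single root cell at level $L+1$.

The cells are nested and have names of $\tilde O(1)$ bits. Points of $X$ in one level-$\ell$ cell are within distance $2^{\ell+1}$, and they coincide if $\ell=0$. We write $|Q|$ for the number of points in cell $Q$.

Choose at most $k$ centers $C^*\subseteq X$ of cost at most $2^z\mathrm{OPT}$. For $c\in C^*$, the integer points within $\ell_\infty$-distance $2^\ell/(2q)$ of $\Phi c$ occupy at most $(1+1/q)^q<3$ level-$\ell$ cells in expectation. So with probability $0.99$ there are at most $K:=300k(L+1)$ such cells over all centers and levels.

Points in any other level-$\ell$ cell are at distance at least $2^\ell/(4q^{3/2})$ from $C^*$. Let $\operatorname{tail}_\ell(h)$ be the number of points outside the $h$ fullest level-$\ell$ cells. Then
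$$\operatorname{tail}_\ell(K)=\tilde O(\mathrm{OPT}/2^{\ell z}).\tag4$$

**Thresholds.** We estimate the tails by subsampling, as in [NS]. At level $\ell\le L$, keep each cell with probability $1/(10K)$, and let $Y$ count the points in kept cells. Let $u$ be the $200K$-th largest cell count. We claim that, with probability at least $0.7$,
$$\max\Big\{u,\ \frac{\operatorname{tail}_\ell(200K)}{800K}\Big\}\le Y\le\frac{\operatorname{tail}_\ell(K)}K.\tag5$$

The upper bound fails with probability at most $0.2$, by a union bound on the $K$ fullest cells and Markov's inequality on the rest. By Chebyshev's inequality, one of the $200K$ fullest cells is kept with probability at least $0.95$, and then $Y\ge u$.

If the second term in the maximum exceeds $u$, the kept tail mass has mean $\mu\ge80u$ and variance at most $u\mu$. It is then at least $\mu/2$ with probability at least $0.95$. This proves the claim.

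The median $\theta_\ell$ of $O(\Lambda)$ copies of $Y$ satisfies (5) whp. Set
$$\varphi=\max_{\ell\le L}2^{\ell z}\theta_\ell,\qquad T_\ell=\varphi/2^{\ell z}.$$
By (4), $K\varphi=\tilde O(\mathrm{OPT})$. Also $T_{L+1}\le|X|$. By (5), at every level $\ell\le L$:

(∗) Only $O(K)$ cells have more than $T_\ell$ points. The cells with at most $2T_\ell$ points hold $O(KT_\ell)$ points in total.

**Representatives and counts.** At each level, hash the cells into $O(K)$ buckets. For every rate $2^{-i}$, subsample the points at that rate and store them in these buckets with their full coordinates.

Suppose $|Q|>T_\ell$. By (∗), with constant probability the other cells in the bucket of $Q$ hold at most $|Q|$ points. At a rate between $1/(8|Q|)$ and $1/(4|Q|)$, the bucket then reveals a point of $Q$ with constant probability. With $O(\Lambda)$ repetitions, whp we obtain a representative $a_Q$ of every such cell and of the root. This takes $\tilde O(kd)$ bits.

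Separately, hash the cells into $O(K/\eta)$ counters and take the minimum over $O(\Lambda)$ repetitions, as in the Count-Min sketch. By (∗), whp every nonempty cell gets an estimate in $[|Q|,|Q|+\eta T_\ell]$. The root is counted exactly.

**Anchors.** Mark the root. Recursively, mark a level-$\ell$ cell if its parent is marked, it has a representative, and its estimate exceeds $2T_\ell$.

Marked cells have at least $T_\ell$ points, and there are $O(K)$ of them per level. An unmarked level-$\ell$ child of a marked cell has at most $2T_\ell$ points.

Let $Q$ be the lowest marked cell containing $x$, and let $\ell$ be its level. Put $a(x)=a_Q$. Put $r_x=2^{\ell+1}$ if $\ell\ge1$, and $r_x=0$ otherwise. By (∗), only $O(KT_{\ell-1})$ points have radius $2^{\ell+1}$. So (A1) holds with $G=\Theta(K(L+1)\varphi)$.

Let $Q$ be a marked level-$\ell$ cell, and let $a$ be its representative or its parent's. Then $f_C(a)=O(2^{\ell z}+f_C(x))$ for every $x\in Q$. Averaging over $Q$ and using $|Q|\ge T_\ell$ gives
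$$T_\ell f_C(a)=O\Big(\varphi+\sum_{x\in Q}f_C(x)\Big).\tag6$$
Dividing by $\varphi$ gives (A2).

The anchor cost equals
$$|X|f_C(a_{\rm root})+\sum_{Q\text{ marked},\,Q\ne\text{root}}|Q|\,\big(f_C(a_Q)-f_C(a_{\operatorname{parent}(Q)})\big).$$
By (6), substituting the estimated counts causes error $\tilde O(\eta)\operatorname{cost}(C)$. Taking $\eta=\varepsilon/\operatorname{poly}(\Lambda)$ proves (a).

**Samples.** Fix $\ell\ge1$. All points of radius $2^{\ell+1}$ have the same probability $p$, and $pT_{\ell-1}=O(t/K)$. We run all $O(\Lambda)$ possible values of $p$ in parallel and select the right one at the end.

Each of the $R$ samples selects identifiers with its own $O(\Lambda)$-wise independent hash function. A point $x$ selected by sample $i$ forms an *item*. Its description consists of $i$, its identifier, its level-$(\ell-1)$ cell and $\pi_ix$.

The items we need lie in *small* cells, meaning those with at most $2T_{\ell-1}$ points. A sum of $O(\Lambda)$-wise independent indicators with mean $\mu$ is $O(\mu+\Lambda)$ whp [SSS]. So each small cell has $O(Rt/K+\Lambda)$ items, and all small cells together have $O(Rt+\Lambda)$.

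Use a table of buckets with $O(K)$ rows and $O(Rt/K+\Lambda)$ columns. Hash an item's cell to choose its row, and hash the pair ($i$, identifier) to choose its column. For an item in a small cell, suitable constants make each of these events have probability at most $1/6$:

- a cell that is not small shares its row;
- an item from the same cell shares its column;
- an item from another small cell shares its bucket.

Thus $O(\Lambda)$ independent tables recover all the needed items whp. An item's cell determines whether its radius is $2^{\ell+1}$ and, if so, its anchor. Since $Rt\ge k$, the space is $\tilde O(Rtb)$. ∎

## 5. Proof of Theorem 2

We hide a table of high-dimensional vectors in the data and read its Fourier coefficients using pairs of centers. Fourier analysis on a cube of logarithmic dimension was used for subspace sketches in [LWW]. The use of distant groups, only one of which is active in a query, follows [HLW, HHLX].

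### 5.1 Distinguishing two tables

Let $s\ge1$ and $N=2^s$. A *table* is a family of unit vectors $(v_y)$ indexed by $y\in\{0,1\}^s$. Encode its entries as the unit vectors
$$\xi_y=\tfrac1{\sqrt2}\big((2y-\mathbf1)/\sqrt s,\ v_y\big).$$
For $D\ge2$ and $\tau,\theta\in[-1,1]$, put
$$A=4(D-1)^2+D^2+1,\qquad h(\tau)=(A-2D\tau)^{z/2},\qquad h_\theta(\tau)=h(\max\{\tau,\theta\}).$$

**Lemma 8.** Suppose two tables satisfy $\sum_y\|v_y-v'_y\|^2=\beta^2N$. Then there are $w$ with $\|w\|\le1$ and $\theta\in[-1,1]$ such that
$$\Big|\sum_y\big[h_\theta(\langle\xi_y,w\rangle)-h_\theta(\langle\xi'_y,w\rangle)\big]\Big|=\Omega\big(\beta D^{z-1}\sqrt N/s^2\big).$$

*Proof.* By Parseval's identity, there are $\sigma\in\{0,1\}^s$ and a unit vector $u$ with
$$\sum_y(-1)^{\sigma\cdot y}\langle u,v_y-v'_y\rangle\ge\beta\sqrt N.$$
Extend the identity function on $[-1,1]$ to a fixed smooth function with compact support. Fourier inversion gives $\tau=\int e^{i\omega\tau}\nu(\omega)\,d\omega$ on $[-1,1]$, where $\int(1+\omega^2)|\nu|=O(1)$. So for some $\omega$,
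$$\Big|\sum_ye^{i\pi\sigma\cdot y}\big(e^{i\omega\langle u,v_y\rangle}-e^{i\omega\langle u,v'_y\rangle}\big)\Big|=\Omega\big((1+\omega^2)\beta\sqrt N\big).$$

The phase $\pi\sigma\cdot y+\omega\langle u,v_y\rangle$ is an affine function of $\xi_y$. Its linear part has norm at most $H=3(s+|\omega|)$. Write this linear part as $Hw$, and put $\psi(\tau)=e^{iH\tau}/H^2$. Then $|\psi'|,|\psi''|\le1$, and
$$\Big|\sum_y\big[\psi(\langle\xi_y,w\rangle)-\psi(\langle\xi'_y,w\rangle)\big]\Big|=\Omega(\beta\sqrt N/s^2).\tag7$$

On $[-1,1]$ we have $|h'|=\Theta(D^{z-1})$ and $|h''|=O(D^{z-2})$. So $\chi=\psi'/h'$ satisfies $|\chi|,|\chi'|=O(D^{1-z})$. Differentiating in $\tau$ verifies the identity
$$\psi(\tau)=\text{const}+\chi(-1)h_{-1}(\tau)+\int_{-1}^1\chi'(\theta)h_\theta(\tau)\,d\theta.$$
Substitute this into (7). The constant cancels, and the remaining coefficients have total mass $O(D^{1-z})$. Hence some $\theta$ has the claimed property. ∎

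### 5.2 The instance

Let $k'=\max\{1,\lfloor k/4\rfloor\}$. If $z\le2$, take $D=2$. Otherwise take $D=\max\{2,\min\{k^{1/z},c_0/\varepsilon\}\}$, for a small constant $c_0$. Let $B=\min\{k',\lceil D^z\rceil\}=\Theta(D^z)$.

Choose unit vectors $q_1,\dots,q_{k'}$ in $O(\log k)$ dimensions with pairwise inner products at most $1/2$. Place points $o_0,\dots,o_B$ at spacing $100D$ along a separate coordinate.

For each *group* $b\in[B]$ and *label* $i\in[k']$, take a table with entries in $\{\pm1/\sqrt{d'}\}^{d'}$. Insert the $N$ points
$$o_b+(2q_i,\ \xi_{b,i,y},\ 0).$$
We will have $s=O(\log(1/\varepsilon))$, so we can take $d'\ge d/2$.

The tables together contain $I=Bk'Nd'$ signs. Restrict these signs to a binary code $\mathcal V$ of relative distance at least $1/4$, with $\log|\mathcal V|=\Omega(I)$.

A *test query* selects one active group $b$. It places a center at $o_{b'}$ for every other group $b'$. For each label $i$, it chooses $\|w_i\|\le1$ and $\theta_i\in[-1,1]$ and places the two centers
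$$o_b+\big(2Dq_i,\ Dw_i,\ D\sqrt{1-\|w_i\|^2}\big),\qquad o_b+\big(2Dq_i,\ 0,\ \sqrt{D^2-2D\theta_i}\big).$$
This uses at most $3k'-1\le k$ centers, and leaves a spare center when $k\ge3$.

Take an active point with label $i'$ and encoding $\xi$. Its squared distance to the nearer center of label $i$ is
$$A+8D(1-\langle q_i,q_{i'}\rangle)-2D\max\{\langle\xi,w_i\rangle,\theta_i\}.$$
This is at least $A+2D$ when $i\ne i'$, and at most $A+2D$ when $i=i'$. So the point costs exactly $h_{\theta_{i'}}(\langle\xi,w_{i'}\rangle)$. Each inactive point costs $5^{z/2}$. Every test query therefore has cost $O(U)$, where $U=k'ND^z$.

Two distinct codewords differ in at least a quarter of the signs of some group. Activate that group. Its tables have parameters $\beta_i$ in Lemma 8 with $\sum_i\beta_i\ge k'/2$.

Choose $(w_i,\theta_i)$ by the lemma. Keep the labels whose differences have the sign with the larger total. For the other labels set $\theta_i=1$, which makes their difference zero. The costs of the two data sets now differ by
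$$\Omega\big(k'D^{z-1}\sqrt N/s^2\big)=\Omega\big(U/(Ds^2\sqrt N)\big).$$

Let $s$ be the largest integer with $s^22^{s/2}\le2c_0/(\varepsilon D)$. For $\varepsilon\le c_0/2$ we have $s\ge1$. The cost difference is then $\Omega(\varepsilon U/c_0)$, and
$$I=\Omega\big(kd\,D^{z-2}\varepsilon^{-2}/\log^4(1/\varepsilon)\big)=\Omega\big(kd\,\Gamma/\log^4(1/\varepsilon)\big).$$

Round all data coordinates to multiples of $\varepsilon/d$. This changes test costs by $O(\varepsilon U)$. After scaling and translation, the points lie in $[\Delta]^d$ for $\Delta=\operatorname{poly}(kd/\varepsilon)$.

For small $c_0$, a correct oracle determines the codeword. Fano's inequality proves part (a).

### 5.3 Sliding windows

We use geometrically weighted blocks, as in [DGIM, WZZ]. Each instance has at most $k^2/\varepsilon^2\le\sqrt W$ points.

Choose independent uniform codewords $V_1,\dots,V_L$. Block $\ell$ consists of $2^\ell$ copies of the instance for $V_\ell$. For some $L=\Omega(\log W)$, all blocks fit in one window. Feed them in the order $L,\dots,1$, and let $\Sigma$ be the resulting memory state.

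Starting from $\Sigma$, append copies of $o_0$ until the window consists exactly of these copies and blocks $\ell,\dots,1$. Put the spare center at $o_0$. Each test query now has cost $O(2^\ell U)$, while changing $V_\ell$ changes some test cost by $\Omega(2^\ell\varepsilon U/c_0)$.

So $\Sigma$ and $V_1,\dots,V_{\ell-1}$ determine $V_\ell$ with probability at least $2/3$. Let $\rho$ be the algorithm's randomness. By the chain rule and Fano's inequality, the space is at least
$$\sum_{\ell=1}^L\mathrm I(\Sigma;V_\ell\mid V_{<\ell},\rho)\ge L\big(\tfrac23\log_2|\mathcal V|-1\big)=\Omega(I\log W).$$
This proves part (b). ∎

## 6. Proof of Theorem 3

Throughout this section $1\le z\le2$. Write $\kappa(v,u)=|\langle v,u\rangle|/(\|v\|\|u\|)$, taken to be $0$ if either vector vanishes. The distance from $v$ to the line $\mathbb Ru$ is $\|v\|\sqrt{1-\kappa^2}$. Since $z\le2$, it follows that
$$\|v\|^z-\|v-u\|^z\le\|v\|^z\kappa(v,u)^2.\tag8$$

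### 6.1 Upper bound

We build $2^{\tilde O(k/\varepsilon)}$ candidate solutions, one of which is near-optimal. The argument adapts the greedy method of [BHI].

Apply Proposition 5(b) with $t=1$, identity matrices, and $R=\tilde O(k/\varepsilon)$ large enough. This stores the sampled points in full, in $\tilde O(kd/\varepsilon)$ bits. Call these points and the anchors *stored*. Let $\zeta=2^{-O(\Lambda)}$ be sufficiently small.

Start with $y_1=\dots=y_k$ equal to a fixed anchor. A *move* replaces one $y_i$ by $y_i+\tau w/\|w\|$. Here $|\tau|\le d\Delta$, and $w\neq0$ is $p-y_i$ or $p-p'$ for stored points $p,p'$. We round $\tau$ and each resulting coordinate to $O(\Lambda)$ bits, with total error at most $\zeta^2$.

The candidates are the results of at most $R$ moves. A move has an $O(\Lambda)$-bit description, so there are $2^{\tilde O(k/\varepsilon)}$ candidates.

**Lemma 9.** For $\varepsilon\le1/20$, with probability $0.99$ some candidate has cost at most $(1+20\varepsilon)\mathrm{OPT}$.

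*Proof.* Fix optimal centers $c_i$ in the convex hull of $X$, with clusters $X_i$. Put $u_i=c_i-y_i$ and
$$P=\sum_i\sum_{x\in X_i}\|x-y_i\|^z.$$
Call $i$ *finished* if $\|u_i\|\le\zeta$. Finished clusters exceed their optimal cost by at most $\varepsilon\,\mathrm{OPT}$ in total. Use the potential
$$\Psi=\sum_{i\text{ unfinished}}\big(1+\ln(\|u_i\|^2/\zeta^2)\big),$$
which is nonnegative and initially $O(k\Lambda)$.

For unfinished $i$, move along $w$ to the point nearest $c_i$. After rounding, this multiplies $\|u_i\|^2$ by at most $1-\kappa(w,u_i)^2+3\zeta$. It therefore lowers $\Psi$ by at least $\kappa(w,u_i)^2-3\zeta$. We skip any move that would increase $\|u_i\|$.

While $P>(1+20\varepsilon)\mathrm{OPT}$, take one of the following steps.

*Case 1: some anchor $a$ and unfinished $i$ have $\kappa(a-y_i,u_i)^2\ge\varepsilon$.* Move $y_i$ along $a-y_i$.

*Case 2: there is no such pair.* For $x\in X_i$ with $i$ unfinished, put
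$$\kappa_x=\max\{\kappa(x-y_i,u_i),\ \kappa(x-a(x),u_i)\},\qquad\rho=\|x-y_i\|.$$
Put $\kappa_x=0$ in finished clusters. We claim that, in unfinished clusters,
$$\rho^z-\|x-c_i\|^z\le2r_x^z\kappa_x^2+8\varepsilon\rho^z.\tag9$$
For $\rho\le r_x$ this follows from (8). For $\rho>r_x$, split $x-y_i$ at $a(x)$ to get
$$\rho\,\kappa(x-y_i,u_i)\le r_x\kappa_x+2\sqrt\varepsilon\,\rho.$$
Then (9) follows from (8) and $\rho^{z-2}\le r_x^{z-2}$.

Summing (9) gives $(1-8\varepsilon)P\le(1+\varepsilon)\mathrm{OPT}+2\sum_xr_x^z\kappa_x^2$. Hence $\sum_xr_x^z\kappa_x^2\ge\varepsilon\,\mathrm{OPT}$.

Take a fresh sample and choose a uniform element of it, if it is nonempty. We have $\sum_xp_x\le2$. By pairwise independence and Jensen's inequality, $x$ is chosen with probability at least $p_x/3\ge r_x^z/(3G)$. Move in the direction attaining $\kappa_x$. The expected drop in $\Psi$ is at least $\varepsilon\,\mathrm{OPT}/(3G)-3\zeta$.

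In both cases the expected drop is $\tilde\Omega(\varepsilon)$. So the expected number of steps is $\tilde O(k/\varepsilon)$. Markov's inequality completes the proof. ∎

In parallel, run Lemma 7 with the same anchoring, fresh randomness and $\tilde O(k/\varepsilon)$ repetitions. This takes $\tilde O(k/\varepsilon^3)$ bits. By a union bound, it estimates the costs of all candidates. We enumerate them and return the best. ∎

### 6.2 Lower bound

**The instance.** Let $k'=\lfloor k/2\rfloor$ and $m=\lfloor c_1/\varepsilon\rfloor$, for a small constant $c_1$. Put $d'=d-m-1\ge m$.

Place $k-k'$ *hubs* $o_b$ at spacing $100$ along one coordinate, each with a large multiplicity polynomial in $k/\varepsilon$. Let $e_1,\dots,e_m$ be further coordinate vectors.

For each $b\le k'$, choose independently a matrix with columns $v_{b,1},\dots,v_{b,m}\in\{\pm1/\sqrt{d'}\}^{d'}$, in the remaining coordinates. Choose it uniformly among such matrices of operator norm at most $c_2$. By the standard norm bound for random sign matrices, at least half of all matrices qualify, for an absolute constant $c_2\ge1$.

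Put $\beta=1/(1000c_2)$. The first part of the stream consists of the hubs and two copies of each point $o_b+e_j+\beta v_{b,j}$. The second part consists of one point $o_b+e_{j_b}$ for each $b\le k'$, with independent uniform indices $j_b$.

We have $\mathrm{OPT}=O(k'm)$, so a $(1+\varepsilon)$-approximation has a center within $\varepsilon$ of each hub. Move these centers onto the hubs. The resulting cost is at most $\mathrm{OPT}+O(\varepsilon k'm)=\mathrm{OPT}+O(c_1k')$. This error term also covers rounding the data to a grid of spacing at most $\varepsilon/d$ containing the hubs.

Call the other $k'$ centers *free*, padding the solution if necessary. Each free center serves points near at most one hub.

**The gain of one center.** Translate a hub to the origin, and write $x_i=e_i+\beta v_{b,i}$ and $j=j_b$. The gain of a free center $c\ne0$ is
$$\gamma(c)=\sum_x(\|x\|^z-\|x-c\|^z)_+,$$
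where the sum is over the non-hub points near this hub.

Let $\hat c=c/\|c\|$. By (8) and $\|x\|\ge1$, each term is at most $\langle x,\hat c\rangle^2$. The norm bound shows that the points $x_i$ together contribute at most $2.001$. On the other hand, $\gamma^*:=\max\gamma\ge\gamma(x_j)\ge2.999$.

Suppose $\gamma(c)\ge2.99$. Then $\langle e_j,\hat c\rangle^2\ge0.989$. So the points $x_i$ with $i\ne j$ contribute at most $0.03$, and each has $\langle x_i,\hat c\rangle\le0.11$.

Each of the three points $x_j,x_j,e_j$ must then gain at least $0.95$. This forces $\|c-e_j\|<0.23$, so $\|c\|>0.77$, and the other points gain nothing. Consequently
$$\gamma(c)=2\|x_j\|^z+1-2\|c-x_j\|^z-\|c-e_j\|^z.$$

The right side is a lower bound on $\gamma$ everywhere. It has a unique maximizer $e_j+\tau\beta v_{b,j}$, where $\tau\in[2/3,1]$. In particular, $\gamma^*$ is the same at every hub $b\le k'$.

By rotational symmetry and compactness, there is a constant $\delta\in(0,0.009)$ such that $\gamma(c)\ge\gamma^*-\delta$ places $c$ within $\beta/10$ of this maximizer. The signs of the last $d'$ coordinates of such a center agree with $v_{b,j}$ in at least $97\%$ of the positions.

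**Decoding.** If $q\ge2$ free centers share a hub, they gain at most $2.001q+1\le q(\gamma^*-\delta)$ together. The total gain must be at least $k'\gamma^*-O(c_1k')$. So for small $c_1$, at least $99\%$ of the first $k'$ hubs have exactly one free center, and that center gains at least $\gamma^*-\delta$.

Let $\Sigma$ be the memory state after the first part. To predict a sign of $v_{b,j}$, continue from $\Sigma$ with $j_b=j$ and the other indices random. Averaged over all $k'md'$ signs, the prediction is correct with probability at least $\frac23\cdot0.99\cdot0.97>0.64$.

The matrices have entropy at least $k'(md'-1)$. By Fano's inequality and concavity of the binary entropy $H_2$, their entropy given $\Sigma$ and the algorithm's randomness is at most $H_2(0.36)\,k'md'$. Hence $\Sigma$ has $\Omega(k'md')=\Omega(kd/\varepsilon)$ bits. ∎
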